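\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}
\setenumerate[1]{label={(\arabic*)}}

\newcommand{\Aug}{\mathrm{Aug}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\uf}{\mathrm{uf}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
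\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Kb}{\overline{\mathrm{K}}_2}
\newcommand{\ep}{\varepsilon}

\title{Arbitrary Fillings, Toric Charts, and Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gao, Shen, and Weng proved that admissible fillings of a positive braid Legendrian link determine cluster seeds of its augmentation variety. We show that, for every positive braid, every exact Lagrangian filling determines a seed of a cluster $\mathrm{K}_2$ structure on this variety, together with a $g$-matrix. If the quiver of the braid is mutation equivalent to an acyclic quiver, or has a dense $g$-vector fan, then this seed belongs to the standard cluster structure. In fact, every open algebraic torus in the augmentation variety is then a standard cluster chart. Consequently, the fillings of an ADE link induce exactly as many charts as there are clusters.
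\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gao, Shen, and Weng \cite{GSW} found a cluster $\mathrm{K}_2$ structure on the augmentation variety of a positive braid Legendrian link. They showed that the fillings assembled from certain elementary cobordisms give cluster seeds. This paper treats fillings whose construction is unknown. The point is that the $\mathrm{K}_2$ class constrains every open algebraic torus in the variety, wherever that torus comes from. We use it to attach a seed to each filling. As an application, we determine all the charts induced by fillings for a class of links that contains the ADE links and infinitely many links of wild type.

\subsection{Context}
Let $\beta$ be a positive braid word, $\Lambda_\beta$ its Legendrian rainbow closure, and $Q_\beta$ its quiver, as in \cite{GSW}. A \emph{filling} means an embedded, oriented, exact Lagrangian filling. We consider the augmentation variety $\Aug(\Lambda_\beta)$ over a field $\bbF$ that is either algebraically closed of characteristic $2$, as in \cite{GSW}, or equal to $\bbC$, as in \cite{CG24}. The cluster structure associated with $Q_\beta$, its seeds, and its charts are called \emph{standard}.

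The augmentations induced by a filling $L$ form an open algebraic torus
\[
T_L\subset \Aug(\Lambda_\beta),
\]
which is a Hamiltonian isotopy invariant. Fillings are expected to be classified by seeds \cite{Cas22,CG24}; see \cite{Cas26} for a recent survey. The closest earlier results are the following.
\begin{itemize}
\item Gao--Shen--Weng \cite[Theorem 1.6]{GSW} proved that $T_L$ is a standard chart if $L$ is \emph{admissible}, that is, a concatenation of saddles, braid moves, cyclic rotations, and minima. Casals--Weng \cite{CW} obtained seeds from fillings equipped with suitable Lagrangian compressing disks.
\item Casals--Gao \cite{CG24} proved that every standard chart is $T_L$ for some $L$. The ADE cases were settled earlier in \cite{Pan,Hug,ABL}.
\item All fillings have been classified for the unknot \cite{EP} and for the Hopf link \cite{Tho}.
\end{itemize}
The first two items concern fillings that come with a construction, so they give lower bounds. To our knowledge, it was open whether an arbitrary filling gives a seed, and whether the fillings of a general ADE link induce only finitely many charts.

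\subsection{From Arbitrary Fillings to Cluster Seeds}
Let $r$ be the number of unfrozen vertices of $Q_\beta$. For a seed with exchange matrix $\ep$ and cluster $\bA=(A_j)$, put $X_k=\prod_jA_j^{\ep_{kj}}$ for each unfrozen $k$. The first result has no hypothesis on the braid or on the filling.

\begin{thm}[Theorems \ref{seed} and \ref{expansion}, Corollary \ref{gmatrix}, and Section \ref{sec fillings}]\label{main1}
Let $L$ be any filling of $\Lambda_\beta$.
\begin{enumerate}
\item The torus $T_L$ is the chart of a seed $(Q_L,\bA_L)$ whose mutations make $\Aug(\Lambda_\beta)$ a cluster $\mathrm{K}_2$ variety. Up to constants, its frozen variables and its $\mathrm{K}_2$ class are the standard ones.
\item In every standard seed, each cluster monomial of $\bA_L$ has the form $c\,A^{g}F(X_1,\dots,X_r)$, where $c\in\bbF^\times$ and $F$ is a polynomial with constant term $1$. Over $\bbC$, it is a scalar multiple of a standard theta function.
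\item The $g$-vectors of $\bA_L$ with respect to the initial seed form a matrix $G_L\in\GL_r(\bbZ)$. The sum $g_L$ of its columns is a Hamiltonian isotopy invariant that determines $T_L$. The chart $T_L$ is standard if and only if $g_L$ lies in the $g$-vector fan of $Q_\beta$.
\end{enumerate}
\end{thm}

Part (3) extends the invariant of \cite[\S3.3]{GSW} from admissible fillings to all fillings.

\subsection{Classification of Toric Charts}
The second result identifies the seed of Theorem \ref{main1} with a standard seed.

\begin{thm}[Theorems \ref{acyclic} and \ref{dense}, and Section \ref{sec fillings}]\label{main2}
Suppose that the unfrozen part of $Q_\beta$ is mutation equivalent to an acyclic quiver, or that its $g$-vector fan is dense. Then every open subvariety of $\Aug(\Lambda_\beta)$ isomorphic to an algebraic torus is a standard chart. In particular, $T_L$ is standard for every filling $L$, and over $\bbC$,
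\[
\{T_L\mid L \text{ is a filling of }\Lambda_\beta\}=\{\text{standard charts of }\Aug(\Lambda_\beta)\}.
\]
\end{thm}

\begin{exmp}
The first hypothesis holds for all braids of finite or affine type. It also holds for all the braids $s_1^as_2^bs_1^cs_2^d$, almost all of which are wild. By \cite[Corollary 1.2]{PY}, the second hypothesis holds in types $\mathrm{E}_7^{(1,1)}$ and $\mathrm{E}_8^{(1,1)}$, which include the $(4,4)$ and $(3,6)$ torus links.
\end{exmp}

\begin{rmk}
Under these hypotheses, the cluster atlas is determined by the underlying variety, so every automorphism of $\Aug(\Lambda_\beta)$ permutes the standard charts. For comparison, the unistructurality theorem of Cao--Li \cite{CL} recovers the clusters once the set of cluster variables is given.
\end{rmk}

\subsection{Finitely Many Charts for Finite Type}
Gao--Shen--Weng \cite[Theorem 1.12]{GSW} constructed infinitely many fillings for each braid of infinite type, and distinguished them by their charts. We prove the converse for charts, with the exact count.

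\begin{cor}\label{main3}
Let $\bbF=\bbC$. The fillings of $\Lambda_\beta$ induce finitely many charts if and only if $\beta$ is of finite type. In that case, the number of charts is the product of the following numbers over the components of the Dynkin type.
\begin{center}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c|c|c|}\hline
$\mathrm{A}_r$ & $\mathrm{D}_r$ & $\mathrm{E}_6$ & $\mathrm{E}_7$ & $\mathrm{E}_8$\\ \hline
$\frac{1}{r+2}\binom{2r+2}{r+1}$ & $\frac{3r-2}{r}\binom{2r-2}{r-1}$ & $833$ & $4160$ & $25080$\\ \hline
\end{tabular}
\end{center}
\end{cor}

Casals \cite[Conjecture 5.1]{Cas22} predicts that these numbers count the Hamiltonian isotopy classes of fillings of the ADE links. By Corollary \ref{main3}, this prediction is equivalent to the statement that two such fillings with the same chart are Hamiltonian isotopic.

\begin{rmk}
Two questions remain open. First, we do not construct Hamiltonian isotopies. Second, for braids outside Theorem \ref{main2}, we do not prove that the seed of $L$ is mutation equivalent to the standard one. The smallest torus links left undecided are $(3,7)$ and $(4,5)$. This question parallels the reachability problem for cluster-tilting objects. In general, one upper cluster algebra can carry two inequivalent cluster structures, as Zhou \cite{Zho} showed for the Markov quiver.
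\end{rmk}

\section{\texorpdfstring{Cluster $\mathrm{K}_2$}{Cluster K2} Structures from Toric Charts}

In this section and the next two, $\bbF$ is any algebraically closed field.

\subsection{Valuations and Symbols on a Torus}
Let $T\cong\Gm^l$ have coordinates $z=(z_1,\dots,z_l)$ and function field $K$. The \emph{monomials} of $T$ are its invertible regular functions $cz^m$. Modulo scalars, they form a lattice $M_T$. A vector $v$ in the dual lattice $N_T$ defines a \emph{monomial valuation}
\[
v\Big(\sum c_mz^m\Big)=\min\{v(m)\mid c_m\neq0\}.
\]
Its residue field $\kappa(v)$ is the function field of the torus with character lattice $v^\perp$.

For $a,b\in K^\times$, write $a\sim_vb$ if $v(a/b-c)>0$ for some $c\in\bbF^\times$. This equivalence relation is compatible with products and inverses. A Laurent polynomial $h$ satisfies $h\sim_vz^m$ exactly when $z^m$ occurs in $h$ and all other terms of $h$ have larger valuation. In particular, equivalent monomials of $T$ are proportional.

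Put $\Omega_T=d\log z_1\wedge\dots\wedge d\log z_l$. Up to sign, it does not depend on the coordinates. The following lemma is standard; compare \cite[\S1]{GHK}.

\begin{lem}\label{poles}
Let $E$ be a prime divisor on a normal variety with function field $K$. Then $\Omega_T$ has at most a simple pole along $E$. The valuations $\ord_E$ for which it has a pole are exactly the primitive vectors of $N_T$.
\end{lem}
\begin{proof}
Choose coordinates with $\ord_Ez_1=a\geq0$ and $\ord_Ez_i=0$ for $i>1$. Write $z_1=\pi^au$, with $\pi$ a uniformizer and $u$ a unit along $E$. Then
\[
\Omega_T=\pm(a\,d\log\pi+d\log u)\wedge d\log z_2\wedge\dots\wedge d\log z_l
\]
has at most a simple pole. If it has a pole, then $a\neq0$ and $z_2,\dots,z_l$ are algebraically independent on $E$. The order of a Laurent polynomial is then $a$ times its lowest exponent of $z_1$. Hence $a=1$ and $\ord_E$ is monomial. Conversely, in suitable coordinates, a primitive vector is the order along $\{z_1=0\}\subset\mathbb{A}^1\times\Gm^{l-1}$, where $\Omega_T$ has a pole.
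\end{proof}

Let $\Kb$ be the Milnor group $\mathrm{K}_2(K)$ modulo the symbols $\{c,a\}$ with $c\in\bbF^\times$. For a valuation $v:K^\times\to\bbZ$ that is trivial on $\bbF^\times$, the tame symbol gives a homomorphism
\[
\partial_v:\Kb\to\kappa(v)^\times/\bbF^\times,\qquad \{a,b\}\mapsto b^{v(a)}/a^{v(b)}.
\]
A class is \emph{unramified} on a smooth variety with function field $K$ if this symbol is trivial along every prime divisor of the variety.

For a skew-symmetric integer matrix $\ep$, put $W(\ep,z)=\sum_{i<j}\ep_{ij}\{z_i,z_j\}$. For every valuation $v$ as above,
\begin{equation}\label{tame}
\partial_vW(\ep,z)=z^{p(v)},\qquad\text{where } p(v)_j=\sum_iv(z_i)\,\ep_{ij}.
\end{equation}

\begin{lem}\label{constant}
A class $W\in\Kb$ that is unramified on $T$ equals $W(\ep,z)$ for a unique $\ep$.
\end{lem}
\begin{proof}
Lift $W$ to $\mathrm{K}_2(K)$. Its tame symbol along a prime divisor $D=\{h_D=0\}$ of $T$ is a constant $c_D$, and $c_D=1$ for almost all $D$. After subtracting $\sum\{h_D,c_D\}$, we may assume that all these symbols equal $1$.

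We induct on $l$, the case $l=0$ being clear. Let $K'=\bbF(z_1,\dots,z_{l-1})$, and let $a\in K'^\times$ be the tame symbol of $W$ at $z_l=0$. Then $W'=W-\{z_l,a\}$ has trivial tame symbol at every closed point of $\mathbb{A}^1_{K'}$. By \cite[Theorem 2.3]{Mil}, such a class lies in $\mathrm{K}_2(K')$. For a prime divisor $D'\subset\Gm^{l-1}$, the symbol of $W$ along $D'\times\Gm$ is
\[
z_l^{-\ord_{D'}a}\cdot\partial_{D'}W'=1.
\]
Since $z_l$ is transcendental over $\bbF(D')$, both factors equal $1$. Thus $a$ is a monomial, and the induction hypothesis applies to $W'$. Uniqueness follows from \eqref{tame} for $v\in N_T$.
\end{proof}

\subsection{Seeds}
A \emph{seed} consists of a torus with coordinates $\bA=(A_1,\dots,A_l)$ and a skew-symmetric integer matrix $\ep$. The indices $1,\dots,r$ are unfrozen and the others are frozen. The quiver of the seed has $[\ep_{ij}]_+=\max\{\ep_{ij},0\}$ arrows from $i$ to $j$.

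For $k\le r$, write $X_k=M_+/M_-$ with $M_\pm=\prod_jA_j^{[\pm\ep_{kj}]_+}$. All the $X_k$ in this paper are nonconstant. The \emph{mutation} at $k$ replaces $A_k$ by
\[
A_k^*=(M_++M_-)/A_k
\]
and replaces $\ep$ by its usual mutation $\ep^*$. It preserves $\Omega_T$ up to sign. It sends $X_k$ to $X_k^{-1}$, and for $j\neq k$,
\begin{equation}\label{Xmut}
X_j^*=\begin{cases}X_j(1+X_k^{-1})^{-\ep_{jk}}&\text{if }\ep_{jk}\geq0,\\ X_j(1+X_k)^{-\ep_{jk}}&\text{if }\ep_{jk}\leq0.\end{cases}
\end{equation}
The Steinberg relation gives $\{A_k,X_k\}=\{A_k^*,X_k^{-1}\}+\{M_-,M_+\}$ in $\Kb$. This yields the identity of Fock--Goncharov \cite[\S6]{FG}:
\begin{equation}\label{Winv}
W(\ep,\bA)=W(\ep^*,\bA^*).
\end{equation}
A seed makes a normal affine variety $Y$ a \emph{cluster $\mathrm{K}_2$ variety} if the tori of all its iterated mutations are open in $Y$ and cover $Y$ up to codimension $2$. In this case $\cO(Y)$ is the upper cluster algebra of the seed.

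\subsection{Toric Charts}
Let $Y$ be a smooth affine variety of dimension $l$ whose coordinate ring is factorial. A \emph{unit} will mean an element of $\cO(Y)^\times$. Fix a nowhere vanishing volume form $\Omega$ on $Y$ and a class $W\in\Kb$ that is unramified on $Y$.

\begin{defn}
A \emph{toric chart} of $Y$ is an open subvariety isomorphic to $\Gm^l$.
\end{defn}

Let $T$ be a toric chart. Since $T$ is affine, its complement is a union of prime divisors $E_k=\{A_k=0\}$, where $A_1,\dots,A_r\in\cO(Y)$ are prime elements. Choose units $A_{r+1},\dots,A_l$ that form a basis of $\cO(Y)^\times/\bbF^\times\subset M_T$. By unique factorization, $\bA=(A_1,\dots,A_l)$ is a coordinate system on $T$. A monomial $A^m$ is regular on $Y$ if and only if $m_1,\dots,m_r\geq0$. The number $r$ does not depend on $T$, so no toric chart properly contains another.

By Lemma \ref{constant}, $W=W(\ep,\bA)$ for a unique $\ep$. This defines a quiver $Q_T$, monomials $X_1,\dots,X_r$, and a linear map $p_T:N_T\to M_T$ as in \eqref{tame}. Let $N_T^\uf=\bbZ^r$ be the sublattice of $N_T$ that vanishes on units. Its standard basis satisfies $A^{p_T(e_k)}=X_k$.

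\begin{assumption}\label{assume}
There is a toric chart $T_0$ such that $\Omega\in\bbF^\times\Omega_{T_0}$, and such that the monomials $X_1,\dots,X_r$ of $T_0$ are part of a basis of $M_{T_0}$.
\end{assumption}

We keep this assumption until the end of Section \ref{sec class}. For $v\in N_T$, put
\[
H_T(v):=A^{p_T(v)}.
\]

\begin{lem}\label{key}
Let $T$ and $T'$ be toric charts.
\begin{enumerate}
\item We have $\Omega\in\bbF^\times\Omega_T$. The set $\cV$ of monomial valuations of $T$ does not depend on $T$.
\item For every $v\in\cV$, we have $H_T(v)\sim_vH_{T'}(v)$.
\item The monomials $X_1,\dots,X_r$ of $T$ are part of a basis of $M_T$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $\Omega$ does not vanish on $T$, it equals $cA^m\Omega_T$. Its order along a primitive $v\in N_T$ is $v(m)-1$. By Lemma \ref{poles} for $T_0$, this is at least $-1$ for all such $v$, so $m=0$. Lemma \ref{poles} now describes the monomial valuations of $T$ in terms of $\Omega$ alone.

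(2) Both functions have valuation $0$, and both represent $\partial_vW$ by \eqref{tame}.

(3) The claim says that $p_T$ sends primitive vectors of $N_T^\uf$ to primitive vectors. The primitive vectors of $N_T^\uf$ are the $v\in\cV$ that vanish on units and have value group $\bbZ$. For such $v$, the vector $p_T(v)$ is primitive if and only if $\partial_vW$ is not a proper power in $\kappa(v)^\times/\bbF^\times$. Neither condition refers to $T$, and the claim holds for $T_0$.
\end{proof}

The resulting bijection $N_T\to N_{T'}$ is not linear in general. We therefore name the chart whenever we add or negate valuations.

\subsection{Mutations of Toric Charts}
We call the coordinates of $T$ \emph{normalized} if $X_k=-1$ on $E_k$ for all $k\le r$. The next theorem is in the spirit of the blowup description of cluster varieties in \cite{GHK,HK}, where a regular $2$-form forces the centers of the blowups to be level sets of the $X_k$.

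\begin{thm}\label{seed}
Every toric chart $T$ has normalized coordinates $\bA$. The mutation of $(Q_T,\bA)$ at $k\le r$ is the seed of a toric chart $\mu_kT$, again with normalized coordinates. The seed $(Q_T,\bA)$ makes $Y$ a cluster $\mathrm{K}_2$ variety.
\end{thm}
\begin{proof}
By \eqref{tame}, the symbol of $W$ along $E_k$ is $X_k|_{E_k}$. This is a nonzero constant because $W$ is unramified. By Lemma \ref{key}(3), we can rescale $A_1,\dots,A_l$ so that all these constants are $-1$.

Fix $k\le r$. The binomial $M_++M_-$ vanishes on $E_k$, so $A_k^*\in\cO(Y)$. The functions $A_k$, $A_k^*$, and $(A_j)_{j\neq k}$ define a morphism
\[
\psi:\ Y\setminus\bigcup_{j\neq k}E_j\longrightarrow Z:=\{aa^*=M_++M_-\}\subset\mathbb{A}^2\times\Gm^{l-1},
\]
which identifies $T$ with $\{a\neq0\}$. Put $b=a^*/M_-$. Since $X_k=ab-1$ is primitive, we have $Z\cong\{ab\neq1\}\times\Gm^{l-2}$. So $Z$ is smooth, and the divisors $\{a=0\}$ and $\{a^*=0\}$ are reduced and irreducible. Moreover $d\log a\wedge d\log X_k=(da\wedge db)/(ab-1)$, so $\Omega_T$ extends to a nowhere vanishing form on $Z$.

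By Lemma \ref{key}(1), this form pulls back to a constant multiple of $\Omega$. Hence $\psi$ is \'etale and birational, and thus an open embedding. Its image is affine, so the complement of the image has pure codimension $1$. This complement lies in the irreducible divisor $\{a=0\}$, which meets the image. Therefore $\psi$ is an isomorphism, and $\mu_kT:=\psi^{-1}\{a^*\neq0\}$ is a toric chart.

We also see that $(A_j)_{j\neq k}$ maps an open subset of $E_k$ onto the hypersurface $\{X_k=-1\}$. So, up to scalars, the only monomials that restrict to nonzero constants on $E_k$ are the powers of $X_k$. This holds for every $k\le r$.

We claim that $A_k^*$ does not vanish on $E_j$ for $j\neq k$. If $\ep_{kj}\neq0$, then exactly one of $M_\pm$ vanishes on $E_j$. If $\ep_{kj}=0$ and $M_++M_-$ vanishes on $E_j$, then $X_k$ is a power of $X_j$, contrary to Lemma \ref{key}(3). This proves the claim. Thus $A_k^*$ is prime, and $\bA^*$ is the coordinate system attached to $\mu_kT$. By \eqref{Winv}, the matrix attached to $\mu_kT$ is $\ep^*$.

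On $\{A_k^*=0\}$ we have $X_k^{-1}=-1$. On $E_j$, the function $X_k^{-1}$ vanishes if $\ep_{jk}>0$, and $X_k$ vanishes if $\ep_{jk}<0$. By \eqref{Xmut}, $X_j^*=-1$ on $E_j$. So $\bA^*$ is normalized, and the construction can be iterated. Finally, $\mu_kT$ contains the generic point of $E_k$. Hence $T,\mu_1T,\dots,\mu_rT$ already cover $Y$ up to codimension $2$.
\end{proof}

\section{Transition Maps between Toric Charts}

We now compare two toric charts without assuming that they are related by mutations. The word \emph{regular} will mean regular on $Y$.

\subsection{Reciprocity}
For $v\in\cV$, the first $r$ entries of $p_T(v)$ form the vector
\[
g_T(v):=\big(-v(X_1),\dots,-v(X_r)\big).
\]
Thus $H_T(v)$ is regular if and only if $g_T(v)\geq0$. The map $g_T:\cV\to\bbZ^r$ is onto by Lemma \ref{key}(3). Hence every monomial of $T$ is a unit times some $H_T(v)$.

\begin{prop}\label{recip}
Let $T,T'$ be toric charts and let $v,w\in\cV$. If $f=H_{T'}(v)$ and $x=H_T(w)^{-1}$ are regular, then
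\[
w(f)=w\big(H_T(v)\big)=v(x).
\]
\end{prop}
\begin{proof}
By Lemma \ref{key}(2), the monomial $H_T(v)$ occurs in the Laurent expansion of $f$ on $T$. Likewise, $H_{T'}(w)^{-1}$ occurs in the expansion of $x$ on $T'$. Therefore
\[
w(f)\le w\big(H_T(v)\big)=v(x)\le v\big(H_{T'}(w)^{-1}\big)=w(f),
\]
where the two equalities come from the skew-symmetry of the matrices of $T$ and $T'$.
\end{proof}

\begin{thm}\label{expansion}
Let $T,T'$ be toric charts, and suppose that $f=H_{T'}(v)$ is regular. Let $\bar v\in\cV$ be the negative of $v$ in $N_{T'}$, and put $g=g_T(v)$.
\begin{enumerate}
\item On $T$ we have $f=c\,H_T(v)\,F(X_1,\dots,X_r)$, where $c\in\bbF^\times$ and $F$ is a polynomial with constant term $1$.
\item Every nonconstant term $X^e$ of $F$ satisfies $\sum_kg_ke_k<0$.
\item The polynomial $F$ has a term $X^d$ that is divisible by all its terms, and
\[
v(A^m)+\bar v(A^m)=-\sum_{k\le r}d_km_k\qquad\text{for all } m\in M_T.
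\]
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{key}(2), the Laurent polynomial $f/H_T(v)$ has a nonzero constant term, and its other terms have positive $v$-valuation. By Proposition \ref{recip}, it has $w$-valuation $0$ whenever $w(X_k)\geq0$ for all $k\le r$. Since the $X_k$ are part of a basis, each of its terms is a multiple of some $X^e$ with $e\geq0$. This proves (1). It also proves (2), because $v(X^e)=-\sum g_ke_k$.

Now replace $W$ by $-W$. This negates $p_T$ and $p_{T'}$ and inverts each $X_k$, and $f$ becomes the monomial attached to $\bar v$. By (1), $f$ is $H_T(\bar v)^{-1}$ times a polynomial in the $X_k^{-1}$ with nonzero constant term. So $F$ has a term $X^d$ divisible by all its terms, and
\[
p_T(d)=-p_T(v)-p_T(\bar v).
\]
The sum $v+\bar v$, taken in $N_T$, vanishes on units because units are monomials of $T'$. Since $p_T$ is injective on $N_T^\uf$, we get $v+\bar v=-d$.
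\end{proof}

\begin{rmk}
For two seeds of one cluster structure, part (1) is the constant term theorem for $F$-polynomials \cite{DWZ,GHKK}. In that setting, Proposition \ref{recip} is a case of theta reciprocity \cite{CMMM}, and $-(v+\bar v)$ computes the $F$-invariant with $f$ \cite{Cao}. The argument above uses none of these results.
\end{rmk}

\subsection{\texorpdfstring{$g$}{g}-Matrices}
Fix a toric chart $T$. By Theorem \ref{expansion}, a regular monomial of any toric chart $T'$ can be written uniquely as $cA^mF(X)$ with $F(0)=1$. Its \emph{$g$-vector} is $(m_1,\dots,m_r)$, and $g$-vectors add under multiplication. Let $G(T')$ be the matrix whose columns are the $g$-vectors of the coordinates $A'_1,\dots,A'_r$ of $T'$. Let $C(T')\subset\bbR^r$ be the cone spanned by these columns.

\begin{cor}\label{gmatrix}
We have $G(T')\in\GL_r(\bbZ)$. The cones of distinct toric charts have disjoint interiors.
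\end{cor}
\begin{proof}
The exponent $m$ extends to a homomorphism $\gamma:M_{T'}\to M_T$, which is the identity on units. Choose $w\in\cV$ with $w(X_k)=1$ for all $k\le r$. Then $A'^n\sim_wA^{\gamma(n)}$ for all $n\in M_{T'}$.

The function $H_T(w)^{-1}$ is a unit times $A_1\cdots A_r$, and it is $\sim_w$-equivalent to a monomial of $T'$ by Lemma \ref{key}(2). Taking the terms of lowest $w$-valuation is multiplicative on $\cO(T')$, and factors of monomials are monomials. So for each $k\le r$ there is an $n$ with $A_k\sim_wA'^n$. Then $A^{\gamma(n)}=A_k$. Hence $\gamma$ is onto, and $G(T')\in\GL_r(\bbZ)$.

Suppose that the interiors of $C(T')$ and $C(T'')$ meet. Then they share a lattice point. By Theorem \ref{expansion}(1), there are $v,u\in\cV$ such that $g_{T'}(v)$ and $g_{T''}(u)$ have positive entries and $g_T(v)=g_T(u)$. Put $\delta=v-u$ in $N_T$, so that $\delta(X_k)=0$ for all $k\le r$.

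Every monomial $h$ of $T''$ is a monomial of $T$ times a rational function of the $X_k$. Therefore $v(h)=u(h)+\delta(h)$. Moreover, $H_T(\delta)$ is a unit, hence a monomial of $T''$. By Lemma \ref{key}(2) it is proportional to $H_{T''}(\delta)$, so $g_{T''}(\delta)=0$. It follows that $g_{T''}(v)=g_{T''}(u)$ has positive entries.

By Theorem \ref{expansion}(2) for the charts $T''$ and $T'$, the function $H_{T'}(v)$ is a monomial of $T''$. Its nonvanishing locus is $T'$. Hence $T''\subset T'$, and so $T''=T'$.
\end{proof}

\section{Classification of Toric Charts}\label{sec class}

\subsection{Acyclic Quivers}
The goal of this subsection is the following result.

\begin{thm}\label{acyclic}
Suppose that the unfrozen part of $Q_{T_0}$ is mutation equivalent to an acyclic quiver. Then every toric chart of $Y$ is obtained from $T_0$ by mutations.
\end{thm}

The plan is to find one cluster variable that is invertible on the given chart, invert it, and induct on $r$. The strict inequality of Theorem \ref{expansion}(2) is what produces this variable.

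\medskip
\noindent\textbf{(I) Preparation.} We first compute the vector $d$ at a sink.

\begin{lem}\label{sink}
In the setting of Theorem \ref{expansion}, let $k$ be a sink of the unfrozen part of $Q_T$, and let $T^*=\mu_kT$. Then $d_k=[-g_k]_+$, and $g_{T^*}(v)_j=g_j-\ep_{jk}d_k$ for $j\neq k$.
\end{lem}
\begin{proof}
We use normalized coordinates. Choose $w\in N_T$ with $g_T(w)=-e_k$, and let $\bar w$ be its negative in $N_T$. Since $d_k$ is the degree of $F$ in $X_k$, we have $d_k=-w(f)-\bar w(f)$.

We have $\ep_{jk}\geq0$ for all $j\le r$, and $\bar w(X_k^{-1})=1$. So \eqref{Xmut} gives $g_{T^*}(\bar w)=-e_k$. Thus
\[
x:=H_T(w)^{-1}=H_T(\bar w)\qquad\text{and}\qquad x^*:=H_{T^*}(\bar w)^{-1}
\]
equal $A_k$ and $A_k^*$ up to units. Proposition \ref{recip} gives $w(f)=v(x)$ and $\bar w(f)=v(x^*)$. Hence $d_k=-v(xx^*)$.

Since $k$ is a sink, $M_+$ is a unit. So $xx^*=u(1+X_k^{-1})$ for a unit $u$. By Lemma \ref{key}(2), $xx^*\sim_{\bar w}1$. Since also $1+X_k^{-1}\sim_{\bar w}1$, the monomial $u$ is constant. Therefore
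\[
d_k=-v(1+X_k^{-1})=[-g_k]_+.
\]
The second formula now follows from \eqref{Xmut}.
\end{proof}

Next we recall two facts about complex representations of an acyclic quiver with matrix $(\ep_{ij})_{i,j\le r}$. Its Euler form
\[
\langle a,b\rangle=\sum_ia_ib_i-\sum_{i,j}[\ep_{ij}]_+a_ib_j
\]
computes $\dim\mathrm{Hom}-\dim\Ext^1$ on dimension vectors, and $\Ext^2$ vanishes. A representation $E$ is \emph{exceptional} if it is indecomposable and $\Ext^1(E,E)=0$. The first fact is essentially due to Schofield \cite[\S4]{Sch}.

\begin{lem}\label{summand}
If $d$ is a dimension vector with $\langle d,d\rangle>0$, then there are a representation $V$ of dimension $d$ and an exceptional representation $E$ with $\Ext^1(E,V)=\Ext^1(V,E)=0$.
\end{lem}
\begin{proof}
By Kac's canonical decomposition \cite{Kac}, a general $V$ of dimension $d$ is a direct sum $\bigoplus V_i$ with $\mathrm{End}(V_i)=\bbC$ and $\Ext^1(V_i,V_j)=0$ for $i\neq j$. It suffices to show that some $V_i$ is exceptional.

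Suppose not. Then $\langle V_i,V_i\rangle\le0$ for all $i$, so there is a nonzero map $V_i\to V_j$ with $i\neq j$. Since $\Ext^1(V_j,V_i)=0$, this map is injective or surjective \cite[Lemma 4.1]{HR}. Accordingly, $\Ext^1(V_j,V_i)$ surjects onto $\Ext^1(V_i,V_i)$ or onto $\Ext^1(V_j,V_j)$. This is a contradiction.
\end{proof}

The second fact is the Caldero--Chapoton formula, proved for acyclic quivers by Caldero--Keller \cite{CK}; see \cite[Theorem 5.1]{DWZ} and \cite[Corollary 6.3]{FZIV} for frozen variables. Consider a seed whose unfrozen part is acyclic. For each exceptional $E$ of dimension $\rho$, some iterated mutation of the seed contains the cluster variable
\begin{equation}\label{CC}
x_E=u\prod_{k\le r}A_k^{-\langle e_k,\rho\rangle}\sum_e\chi\big(\mathrm{Gr}_e(E)\big)X^e.
\end{equation}
Here $u$ is a monomial in the frozen variables, and $\mathrm{Gr}_e(E)$ is the variety of subrepresentations of dimension $e$. The formula holds over $\bbZ$, and hence over $\bbF$.

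\medskip
\noindent\textbf{(II) Finding a Common Variable.}

\begin{prop}\label{common}
Let $r\geq1$, and let $T,T'$ be toric charts such that the unfrozen part of $Q_T$ is acyclic. Then some unfrozen cluster variable of an iterated mutation of $T$ is a monomial of $T'$.
\end{prop}
\begin{proof}
Choose $v$ with $g_{T'}(v)=(1,\dots,1)$, and define $f,\bar v,g,d$ as in Theorem \ref{expansion}. It suffices to find an unfrozen cluster variable $x$ with
\begin{equation}\label{width}
v(x)+\bar v(x)\geq0.
\end{equation}
Indeed, by Theorems \ref{seed} and \ref{expansion}, $x$ is a monomial of $T'$ times a polynomial $F'(X')$ with constant term $1$. Since $v(X_k')=-1$ and $\bar v(X'_k)=1$, the left side of \eqref{width} is $-\deg F'$. So \eqref{width} forces $F'=1$.

If some $d_k=0$, then $x=A_k$ satisfies \eqref{width} by Theorem \ref{expansion}(3). We therefore assume that all $d_k>0$.

Number the unfrozen vertices so that every arrow $j\to k$ has $j>k$. Then $k$ is a sink for the chart $\mu_{k-1}\cdots\mu_1T$. This chart still has $A_k$ as a coordinate, so it gives the same value $d_k=-v(A_k)-\bar v(A_k)$. Applying Lemma \ref{sink} repeatedly, we get
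\[
d_k=\Big[-g_k+\sum_{i<k}\ep_{ki}d_i\Big]_+.
\]
Since $d_k>0$, this says $-g_k=\langle e_k,d\rangle$. Theorem \ref{expansion}(3) gives
\[
v(X_k)+\bar v(X_k)=-\sum_{j\le r}\ep_{kj}d_j=\langle e_k,d\rangle-\langle d,e_k\rangle.
\]
Therefore
\begin{equation}\label{euler}
v(X^e)=\langle e,d\rangle,\qquad \bar v(X^e)=-\langle d,e\rangle\qquad\text{for all }e\in\bbZ^r.
\end{equation}

The term $X^d$ occurs in $F$, so $\langle d,d\rangle>0$ by Theorem \ref{expansion}(2). Take $V$ and $E$ from Lemma \ref{summand}, and let $\rho$ be the dimension of $E$. If $E'\subset E$ has dimension $e$, then $\Ext^1(E',V)$ and $\Ext^1(V,E/E')$ vanish, being quotients of $\Ext^1(E,V)$ and $\Ext^1(V,E)$. Hence
\[
\langle e,d\rangle\geq0\qquad\text{and}\qquad\langle d,e\rangle\le\langle d,\rho\rangle.
\]
By \eqref{euler}, the sum in \eqref{CC} contributes at least $-\langle d,\rho\rangle$ to $v(x_E)+\bar v(x_E)$. By Theorem \ref{expansion}(3), the monomial in front of it contributes exactly $\langle d,\rho\rangle$. So $x_E$ satisfies \eqref{width}.
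\end{proof}

\medskip
\noindent\textbf{(III) Proof of Theorem \ref{acyclic}.}
We induct on $r$. If $r=0$, then $Y$ is the only toric chart. Let $r\geq1$ and let $T'$ be a toric chart. By Proposition \ref{common}, there are an iterated mutation $T_1$ of $T_0$ and an unfrozen variable $x$ of $T_1$ such that
\[
T_1\cup T'\subset Y_x:=\{x\neq0\}.
\]
The variety $Y_x$ is smooth and affine, with factorial coordinate ring. By Lemma \ref{key}, it satisfies Assumption \ref{assume} with the chart $T_1$. Its quiver is $Q_{T_1}$ with the vertex of $x$ frozen.

A full subquiver of a quiver that is mutation equivalent to an acyclic quiver has the same property \cite{BMR,War}. By induction, $T'$ is obtained from $T_1$ by mutations in $Y_x$. These are also mutations in $Y$. \qed

\subsection{Dense \texorpdfstring{$g$}{g}-Vector Fans}
Take $T_0$ as the reference chart. By the separation formula \cite[Corollary 6.3]{FZIV} and the constant term theorem \cite{DWZ}, the cones $C(T_1)$ of its iterated mutations $T_1$ are the maximal cones of the usual \emph{$g$-vector fan}.

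\begin{thm}\label{dense}
A toric chart $T'$ is obtained from $T_0$ by mutations if and only if the interior of $C(T')$ meets the $g$-vector fan. In particular, if the fan is dense in $\bbR^r$, then every toric chart is obtained from $T_0$ by mutations.
\end{thm}
\begin{proof}
All the cones are full-dimensional by Corollary \ref{gmatrix}. So if the interior of $C(T')$ meets $C(T_1)$, then it meets the interior of $C(T_1)$. The same corollary gives $T'=T_1$. The converse is clear.
\end{proof}

\section{From Arbitrary Fillings to Clusters}\label{sec fillings}

\subsection{Augmentation Varieties}
We return to the fields of the introduction. Let $\beta$ have length $l$, and place one marked point at each right cusp of $\Lambda_\beta$. A filling $L$, with a spin structure if $\bbF=\bbC$, induces a morphism $\alpha_L$ from its torus of decorated rank one local systems to $\Aug(\Lambda_\beta)$ \cite{EHK,Kar,CN}. We use the following known results.

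\begin{thm}\label{input}\leavevmode
\begin{enumerate}
\item The variety $\Aug(\Lambda_\beta)$ is the nonvanishing locus of a polynomial on $\mathbb{A}^l$. It is a cluster $\mathrm{K}_2$ variety with quiver $Q_\beta$, and distinct standard seeds have distinct charts.
\item For every filling $L$, the morphism $\alpha_L$ is an open embedding. Its image $T_L$ depends only on the Hamiltonian isotopy class of $L$.
\item Over $\bbC$, every standard chart equals $T_L$ for some filling $L$.
\end{enumerate}
\end{thm}

In characteristic $2$, part (1) is \cite[Theorem 1.2, \S2.2, Appendix A]{GSW}, and part (2) is in \cite[\S\S1.3, 3.1]{GSW}. Over $\bbC$, see \cite{SW} and \cite[\S1]{CG24}. The injectivity in (2) comes from the Seidel isomorphism with local coefficients \cite{EL,GR}. Part (3) is \cite[Corollary 1.3]{CG24}. That paper uses one marked point per component; additional marked points multiply the source and the target of $\alpha_L$ by the same torus.

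We discard the arrows of $Q_\beta$ between frozen vertices. This does not affect the charts or the cluster variables. The \emph{standard $\mathrm{K}_2$ class} is then the class $W(\ep,\bA)\in\Kb$ of the initial seed.

\begin{prop}\label{check}
The variety $Y=\Aug(\Lambda_\beta)$ satisfies Assumption \ref{assume}, with $T_0$ the initial chart and $W$ the standard class. The seed attached to $T_0$ in Theorem \ref{seed} can be taken to be the initial seed.
\end{prop}
\begin{proof}
By Theorem \ref{input}(1), $Y$ is smooth and affine, and $\cO(Y)$ is factorial. Every prime divisor of $Y$ meets a standard chart. Hence $\Omega_{T_0}$ extends to a nowhere vanishing form on $Y$, and $W$ is unramified by \eqref{Winv}.

For the rank condition, temporarily label each vertex of $Q_\beta$ by the position of the crossing immediately to its left. A vertex $k$ is unfrozen exactly when there is a later crossing on the same level. Let $k^+$ be the first such crossing. All arrows at $k$ are created by crossings in positions at most $k^+$, and a crossing only creates arrows between vertices whose labels do not exceed its position. Thus $\ep_{kk^+}=1$ and $\ep_{kj}=0$ for $j>k^+$. The submatrix with rows $k$ and columns $k^+$, ordered by $k^+$, is therefore unitriangular. So the $X_k$ are part of a basis of $M_{T_0}$.

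A monomial in the initial cluster is regular on $Y$ if and only if its unfrozen exponents are nonnegative. Indeed, cluster variables are regular, frozen variables are invertible, and an unfrozen $A_k$ is not invertible on the adjacent chart. Every factor of a regular monomial is again a monomial. It follows that the frozen variables form a basis of the units modulo scalars, and that the unfrozen variables are prime. The exchange relation gives $X_k=-1$ on $\{A_k=0\}$, so the initial cluster is normalized.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{input}(2), $T_L$ is a toric chart, and Proposition \ref{check} allows us to apply the preceding sections. Part (1) is Theorem \ref{seed}. The first claim of part (2) is Theorem \ref{expansion}(1). Part (3) follows from Corollary \ref{gmatrix} and Theorem \ref{dense}, because $g_L$ depends only on $T_L$ and lies in the interior of $C(T_L)$.

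It remains to treat theta functions, so let $\bbF=\bbC$. The quiver $Q_\beta$ has full rank and a reddening sequence \cite{SW}. Hence the standard theta functions form a basis of $\cO(Y)$ \cite{GHKK}. By the valuative independence theorem \cite{CMMM},
\[
v\Big(\sum c_m\vartheta_m\Big)=\min_{c_m\neq0}v(\vartheta_m)\qquad\text{for all }v\in N_{T_0}=\cV.
\]
Expand a cluster monomial $f$ of $\bA_L$ in this basis, and let $\vartheta_m$ occur in the expansion. Then $\vartheta_m/f$ is a Laurent polynomial on $T_L$ with $v(\vartheta_m/f)\geq0$ for all $v\in\cV=N_{T_L}$. Such a Laurent polynomial is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Proposition \ref{check}, the iterated mutations of $T_0$ are the standard charts. Theorems \ref{acyclic} and \ref{dense} show that there are no other toric charts. The statements on fillings follow from Theorem \ref{input}(2) and (3).
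\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
If $\beta$ is of infinite type, then there are infinitely many standard seeds \cite{FZII}. Theorem \ref{input}(1) and (3) then give infinitely many charts $T_L$. If $\beta$ is of finite type, then the unfrozen part of $Q_\beta$ is mutation equivalent to a disjoint union of Dynkin quivers, which is acyclic. By Theorems \ref{main2} and \ref{input}(1), the charts $T_L$ are in bijection with the clusters. Their number is the product of the generalized Catalan numbers in the table \cite{FZY,FZII}.
\end{proof}

\begin{thebibliography}{CMMM25}

\bibitem[ABL22]{ABL} B.~H. An, Y.~Bae, and E.~Lee. Lagrangian fillings for Legendrian links of finite or affine Dynkin type. arXiv:2201.00208, 2022.

\bibitem[BMR08]{BMR} A.~B. Buan, B.~R. Marsh, and I.~Reiten. Cluster mutation via quiver representations. \emph{Comment. Math. Helv.}, 83:143--177, 2008.

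\bibitem[Cao23]{Cao} P.~Cao. $F$-invariant in cluster algebras. arXiv:2306.11438, 2023.

\bibitem[Cas22]{Cas22} R.~Casals. Lagrangian skeleta and plane curve singularities. \emph{J. Fixed Point Theory Appl.}, 24, 2022. arXiv:2009.06737.

\bibitem[Cas26]{Cas26} R.~Casals. Algebraic and geometric aspects of Demazure weaves. arXiv:2611.17155, 2026.

\bibitem[CG24]{CG24} R.~Casals and H.~Gao. A Lagrangian filling for every cluster seed. \emph{Invent. Math.}, 237, 2024. arXiv:2308.00043.

\bibitem[CK06]{CK} P.~Caldero and B.~Keller. From triangulated categories to cluster algebras. II. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 39:983--1009, 2006.

\bibitem[CL20]{CL} P.~Cao and F.~Li. Unistructurality of cluster algebras. \emph{Compos. Math.}, 156, 2020. arXiv:1809.05116.

\bibitem[CMMM25]{CMMM} M.-W. Cheung, T.~Magee, T.~Mandel, and G.~Muller. Valuative independence and cluster theta reciprocity. arXiv:2505.09585, 2025.

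\bibitem[CN22]{CN} R.~Casals and L.~Ng. Braid loops with infinite monodromy on the Legendrian contact DGA. \emph{J. Topol.}, 15, 2022. arXiv:2101.02318.

\bibitem[CW24]{CW} R.~Casals and D.~Weng. Microlocal theory of Legendrian links and cluster algebras. \emph{Geom. Topol.}, 28:901--1000, 2024.

\bibitem[DWZ10]{DWZ} H.~Derksen, J.~Weyman, and A.~Zelevinsky. Quivers with potentials and their representations II: applications to cluster algebras. \emph{J. Amer. Math. Soc.}, 23:749--790, 2010.

\bibitem[EHK16]{EHK} T.~Ekholm, K.~Honda, and T.~K\'alm\'an. Legendrian knots and exact Lagrangian cobordisms. \emph{J. Eur. Math. Soc.}, 18:2627--2689, 2016.

\bibitem[EL23]{EL} T.~Ekholm and Y.~Lekili. Duality between Lagrangian and Legendrian invariants. \emph{Geom. Topol.}, 27:2049--2179, 2023.

\bibitem[EP96]{EP} Y.~Eliashberg and L.~Polterovich. Local Lagrangian $2$-knots are trivial. \emph{Ann. of Math.}, 144:61--76, 1996.

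\bibitem[FG09]{FG} V.~Fock and A.~Goncharov. Cluster ensembles, quantization and the dilogarithm. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 42:865--930, 2009.

\bibitem[FZ03a]{FZII} S.~Fomin and A.~Zelevinsky. Cluster algebras. II. Finite type classification. \emph{Invent. Math.}, 154:63--121, 2003.

\bibitem[FZ03b]{FZY} S.~Fomin and A.~Zelevinsky. $Y$-systems and generalized associahedra. \emph{Ann. of Math.}, 158:977--1018, 2003.

\bibitem[FZ07]{FZIV} S.~Fomin and A.~Zelevinsky. Cluster algebras. IV. Coefficients. \emph{Compos. Math.}, 143:112--164, 2007.

\bibitem[GHK15]{GHK} M.~Gross, P.~Hacking, and S.~Keel. Birational geometry of cluster algebras. \emph{Algebr. Geom.}, 2:137--175, 2015.

\bibitem[GHKK18]{GHKK} M.~Gross, P.~Hacking, S.~Keel, and M.~Kontsevich. Canonical bases for cluster algebras. \emph{J. Amer. Math. Soc.}, 31:497--608, 2018.

\bibitem[GR23]{GR} H.~Gao and D.~Rutherford. Non-fillable augmentations of twist knots. \emph{Int. Math. Res. Not.}, 2023. arXiv:2103.03951.

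\bibitem[GSW24]{GSW} H.~Gao, L.~Shen, and D.~Weng. Augmentations, fillings, and clusters. \emph{Geom. Funct. Anal.}, 34, 2024. arXiv:2008.10793.

\bibitem[HK18]{HK} P.~Hacking and S.~Keel. Mirror symmetry and cluster algebras. In \emph{Proceedings of the International Congress of Mathematicians}, Rio de Janeiro, 2018.

\bibitem[HR82]{HR} D.~Happel and C.~M. Ringel. Tilted algebras. \emph{Trans. Amer. Math. Soc.}, 274:399--443, 1982.

\bibitem[Hug23]{Hug} J.~Hughes. Weave-realizability for $D$-type. \emph{Algebr. Geom. Topol.}, 23, 2023.

\bibitem[Kac82]{Kac} V.~G. Kac. Infinite root systems, representations of graphs and invariant theory. II. \emph{J. Algebra}, 78:141--162, 1982.

\bibitem[Kar20]{Kar} C.~Karlsson. A note on coherent orientations for exact Lagrangian cobordisms. \emph{Quantum Topol.}, 11:1--54, 2020.

\bibitem[Mil70]{Mil} J.~Milnor. Algebraic $K$-theory and quadratic forms. \emph{Invent. Math.}, 9:318--344, 1970.

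\bibitem[Pan17]{Pan} Y.~Pan. Exact Lagrangian fillings of Legendrian $(2,n)$ torus links. \emph{Pacific J. Math.}, 289:417--441, 2017.

\bibitem[PY23]{PY} P.-G. Plamondon and T.~Yurikusa. Tame algebras have dense $\mathbf{g}$-vector fans. With an appendix by B.~Keller. \emph{Int. Math. Res. Not.}, 2023. arXiv:2007.04215.

\bibitem[Sch92]{Sch} A.~Schofield. General representations of quivers. \emph{Proc. London Math. Soc.}, 65:46--64, 1992.

\bibitem[SW21]{SW} L.~Shen and D.~Weng. Cluster structures on double Bott--Samelson cells. \emph{Forum Math. Sigma}, 9, 2021. arXiv:1904.07992.

\bibitem[Tho25]{Tho} B.~Thomson. The Legendrian Hopf link has exactly two Lagrangian fillings. Preprint, 2025.

\bibitem[War11]{War} M.~Warkentin. Subquivers of mutation-acyclic quivers are mutation-acyclic. arXiv:1102.3382, 2011.

\bibitem[Zho20]{Zho} Y.~Zhou. Cluster structures and subfans in scattering diagrams. \emph{SIGMA}, 16, 2020.

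\end{thebibliography}

\end{document}
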